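\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sT}{\mathcal{T}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Stable birational types of cubic sections]{On the stable birational type of cubic sections and complete intersections}
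\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general cubic section of a complex projective variety of positive sectional genus is not stably birational to any variety of smaller dimension, and is not retract rational. The same holds for sections of degree at least four of any non-linear variety, and for very general complete intersections of codimension at least two whose type is neither $(2,\dots,2)$ nor $(2,3)$. There is no upper bound on the dimension. The proof specializes $R$-equivalence to a fibration in affine cubics over a curve, and shows that the diagonal of the generic fiber of this fibration cannot be moved onto a divisor.
\end{abstract}

\maketitle

\section{Introduction, statement of the problem and background}\label{sIntro}

The ground field is $\CC$ unless another one is named. Let $V\subset\PP^N$ be an irreducible projective variety of dimension $n+1\ge 2$, possibly singular, and let
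\[
X=V\cap\{G=0\}
\]
be its intersection with a very general hypersurface of degree $d$. One would like to know for which $d$ the variety $X$ can be stably rational, or more generally stably birational to a variety of dimension less than $n$. Call $X$ a \emph{rational retract} of a variety $X'$ if there are rational maps $i\colon X\dashrightarrow X'$ and $r\colon X'\dashrightarrow X$ such that $r\circ i$ is defined and is the identity. By the \emph{sectional genus} of $V$ we mean the geometric genus of its intersection with a general linear subspace of codimension $n$. We prove

\begin{theorem}\label{tMain}
Suppose that one of the following holds:
\begin{enumerate}
\item $d=3$ and $V$ has positive sectional genus;
\item $d\ge 4$ and $V$ is not a linear subspace.
\end{enumerate}
Then a very general section $X$ of $V$ of degree $d$ is not a rational retract of $W\times\PP^m$ for any $m\ge 0$ and any variety $W$ with $\dim W<\dim X$. In particular, $X$ is not stably birational to a variety of smaller dimension, is not retract rational, and is not ruled.
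\end{theorem}

\begin{corollary}\label{cCI}
The conclusion of Theorem \ref{tMain} holds for a very general complete intersection of type $(d_1,\dots,d_c)$ and of any positive dimension, provided that $c\ge 2$, all $d_i\ge 2$, and the type is neither $(2,\dots,2)$ nor $(2,3)$.
\end{corollary}

The degree in (1) cannot be lowered. An intersection of two quadrics has sectional genus one, and its general quadric sections are rational as soon as their dimension is at least five, because they then contain a plane.

\medskip

Let us recall what was known. The degeneration method of Voisin \cite{Voi15} and Colliot-Th\'el\`ene--Pirutka \cite{CTP16} was applied to hypersurfaces in projective space by Totaro \cite{To16} and Schreieder \cite{Sch19}, and to complete intersections by Chatzistamatiou--Levine \cite{CL17} and Lange--Zhang \cite{LZ25}. Further cases are due to Nicaise--Ottem \cite{NO22}, who use the motivic volume, and to Ottem \cite{Ot26}. In these works the dimension is bounded in terms of the degrees. Hotchkiss \cite{Ho26} removed this bound for hypersurfaces of degree at least five, and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26} removed it for quartics. Liang--Xu \cite{LX26} extended these theorems to complete intersections in products of projective spaces with one equation of degree at least four in every factor, and obtained lower degrees in $(\PP^N)^r$ for $r\ge 2$. For complete intersections of quadrics and cubics in one projective space, all published results that we know of still require the dimension to be bounded. Ruledness was excluded by Koll\'ar \cite{Ko95} for very general hypersurfaces whose degree is at least about two thirds of the dimension; see \cite{Fi26} for a recent improvement.

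The theorems of \cite{Ho26}, \cite{BBPZ26} and \cite{LX26} exclude a decomposition of the diagonal, hence the case of Theorem \ref{tMain} in which $W$ is a point. To treat all $W$ at once we use the following notion.

\begin{definition}\label{dShrink}
A projective variety $X$ over an algebraically closed field $\Bbbk$ is \emph{shrinkable} if there is a rational map $\varphi\colon X\times\Aff^1\dashrightarrow X$ whose restriction $\varphi_0$ to $X\times\{0\}$ is the identity, and whose restriction $\varphi_1$ to $X\times\{1\}$ is not dominant.
\end{definition}

This is a birational property: the condition on $\varphi_1$ says that the valuation of the divisor $X\times\{1\}$ is nontrivial on $\varphi^*\Bbbk(X)$. By spreading out and specializing $\varphi$, one sees that it is also unaffected by an extension of algebraically closed ground fields.

Two $F$-points of a proper scheme $T$ over a field $F$ are \emph{$R$-equivalent} if they can be joined by a chain of morphisms $\gamma_j\colon\PP^1_F\to T$ with $\gamma_j(1)=\gamma_{j+1}(0)$. If $X$ is shrinkable, then its generic point is $R$-equivalent over $\Bbbk(X)$ to a point of a proper closed subvariety. We shall specialize this relation by means of the following theorem, quoted from \cite[Th\'eor\`eme 6.1]{CT18}, where a detailed proof in the projective case is credited to Madore. Specialization to singular fibers was used to separate $R$-equivalence classes by Koll\'ar in \cite{Ko04}.

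\begin{theorem}\label{tR}
Let $A$ be an excellent discrete valuation ring with fraction field $L$ and residue field $F$, and let $T$ be a projective $A$-scheme. Then the reduction map $T(L)=T(A)\to T(F)$ sends $R$-equivalent points of $T_L$ to $R$-equivalent points of $T_F$.
\end{theorem}

The proof of Theorem \ref{tMain} is built around the cubic polynomial
\begin{equation}\label{fChain}
f_n(z_1,\dots,z_n)=z_1^2+z_1z_2^2+z_2z_3^2+\dots+z_{n-1}z_n^2,
\end{equation}
and has two steps.

\begin{itemize}
\item[Step 1.]
We degenerate an open subset of $X$ to a fibration $\{f_n(z)=t\}$ over a curve $Z$ of positive genus, where $t$ is a function on $Z$. Rational curves cannot move along $Z$. So if $X$ were shrinkable, the diagonal of the \emph{generic fiber} of this fibration could be moved onto a divisor.
\item[Step 2.]
We show that the diagonal of this generic fiber cannot be so moved.
\end{itemize}

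In Step 1 we rescale the normal coordinates of a subvariety with different weights, a device that is also used in \cite{BBPZ26}, and we work with the diagonal class of an open variety as Lange and Schreieder do in \cite{LS25}.

The difficulty lies in Step 2. Cubic hypersurfaces without a decomposition of the diagonal are known over various non-closed fields, see \cite{CL17} and \cite{CT18}, but over extensions of $\CC$ those constructions use more and more independent parameters as the dimension grows. We have only the one parameter $t$. We exploit the fact that, after a base change ramified to order $2^{n-1}$, the fiber $\{f_n=t\}$ becomes the generic quadratic twist of a double cover branched along $\{f_{n-1}=t\}$. This makes an induction on $n$ possible, provided that one carries along a statement about correspondences (Proposition \ref{pInduction}). No unramified cohomology class and no Pfister form enters the argument.

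The method has two limitations. It says nothing about cubic sections of varieties of sectional genus zero, and thus nothing about cubic hypersurfaces or the type $(2,3)$. It also does not exclude a decomposition of the diagonal of $X$, because rational equivalences of zero-cycles can move along $Z$.

\medskip

In Section \ref{sDeg} we state the result of Step 2 as Theorem \ref{tChain}, carry out Step 1, and deduce Theorem \ref{tMain} and Corollary \ref{cCI}. Section \ref{sInd} contains the induction, for divisors given by weighted homogeneous equations. In Section \ref{sLimit} we pass to arbitrary divisors and finish the proof of Theorem \ref{tChain}.

\section{Weighted degenerations along a curve of positive genus}\label{sDeg}

We first explain why shrinkability is the property to be excluded.

\begin{lemma}\label{lRetract}
If a projective variety $X$ is a rational retract of $W\times\PP^m$ with $\dim W<\dim X$, then $X$ is shrinkable.
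\end{lemma}

\begin{proof}
Choose a chart $\Aff^m\subset\PP^m$ such that $i$ sends the generic point of $X$ to a $\CC(X)$-point $(w,a)$ of $W\times\Aff^m$. The map $r$ is defined at $(w,a)$, hence on a dense open subset of $\{w\}\times\Aff^m_{\CC(X)}$. This subset contains a point $(w,a_0)$ with $a_0\in\Aff^m(\CC)$. Put
\[
\varphi(x,s)=r\bigl(w(x),\,(1-s)a(x)+sa_0\bigr).
\]
Then $\varphi_0$ is the identity, and $\varphi_1$ factors through a subvariety of $W$.
\end{proof}

Define positive odd integers $a_1,a_2,a_3,a_4,\ldots=1,1,3,5,\ldots$ by
\begin{equation}\label{fA}
a_1=1,\qquad a_j+a_{j+1}=2^j .
\end{equation}
The polynomial $f_n$ of \eqref{fChain} is homogeneous of degree $2^n$ if $z_j$ is given the weight
\begin{equation}\label{fWeights}
w_j^{(n)}=2^{n-j}a_j,\qquad 1\le j\le n .
\end{equation}
From now on, a polynomial in $\CC[z_1,\dots,z_n]$ is called \emph{homogeneous} if it is so for these weights. Let $\tau$ be an indeterminate and put
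\[
Y_n=\{f_n(z)=\tau\}\subset\Aff^n_{\CC(\tau)} .
\]
This is the generic fiber of $f_n\colon\Aff^n\to\Aff^1$. It is smooth by the Euler relation, and for $n\ge 2$ it is geometrically integral (Lemma \ref{lCubics} below). For a scheme $T$ of finite type over a field we write
\[
\Ch(T)=\CH_0(T)/2 .
\]

\begin{theorem}\label{tChain}
Let $K$ be a field with $\CC(\tau)\subset K\subset\CC((\tau))$, let $n\ge 1$, and let $U$ be any dense open subset of $(Y_n)_K$. Then the generic point of $U$, viewed as a $K(U)$-point, has nonzero class in $\Ch(U_{K(U)})$.
\end{theorem}

We postpone the proof and derive the main results from this theorem. They are instances of the following criterion.

\begin{proposition}\label{pCriterion}
Let $V$ be an irreducible projective variety of dimension $n+1\ge 2$, and let $\Lambda$ be a space of sections of a line bundle which embeds $V$. Let $V^\circ\subset V$ be a smooth affine open subset on which the bundle is trivialized, so that $\Lambda\subset\sO(V^\circ)$. Suppose that there are $h_1,\dots,h_n,t\in\sO(V^\circ)$ such that
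\begin{enumerate}
\item the subscheme $Z=\{h_1=\dots=h_n=0\}$ of $V^\circ$ is a smooth irreducible curve of positive geometric genus;
\item the restriction of $t$ to $Z$ has a simple zero;
\item $t$ and $f_n(h_1,\dots,h_n)$ belong to $\Lambda$.
\end{enumerate}
Then the zero locus of a very general element of $\Lambda$ is not shrinkable.
\end{proposition}

\begin{proof}
Let $\Bbbk\subset\CC$ be a countable algebraically closed field over which all the data are defined. Let $G\in\Lambda$ have algebraically independent coordinates over $\Bbbk$ in a basis defined over $\Bbbk$, and suppose that its zero locus is shrinkable. Write $w_j=w_j^{(n)}$, let $\varepsilon$ be an indeterminate, and put
\[
G_\varepsilon=f_n(h_1,\dots,h_n)-\varepsilon^{2^n}t+\varepsilon^{2^n+1}G\ \in\ \Lambda\otimes\CC(\varepsilon).
\]
The coordinates of $G_\varepsilon$ are again algebraically independent over $\Bbbk$. So the zero locus of $G$, and the zero locus $X_\varepsilon$ of $G_\varepsilon$ taken over $\overline{\CC(\varepsilon)}$, are both base changes of the geometric generic member of the linear system over $\Bbbk$. Hence $X_\varepsilon$ is integral, by Bertini's theorem, and shrinkable. Choose a finite extension $K_1$ of $\CC(\varepsilon)$ over which a map $\varphi$ as in Definition \ref{dShrink} is defined, and a discrete valuation ring $R$ of $K_1$ dominating $\CC[\varepsilon]_{(\varepsilon)}$. Its residue field is $\CC$.

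\emph{The model.} Let $\sX\subset(V^\circ\setminus\{t=0\})\times\Aff^n\times\Spec R$ be defined by
\begin{equation}\label{fModel}
h_j=\varepsilon^{w_j}z_j\quad(1\le j\le n),\qquad f_n(z)-t+\varepsilon G=0 .
\end{equation}
By the homogeneity of $f_n$, its generic fiber is an open subset of $X_\varepsilon$. Its special fiber is
\[
\sY=\{(p,z)\in Z\times\Aff^n \mid f_n(z)=t(p)\ne 0\}.
\]
The differentials $dh_j$ are independent along $Z$, and $df_n\neq 0$ where $f_n\ne0$. So $\sX$ is smooth over $R$ along $\sY$, and in particular it is flat over $R$ and integral. By (2), completion at a simple zero of $t$ gives inclusions
\[
\CC(\tau)\subset K:=\CC(Z)\subset\CC((\tau)),\qquad \tau=t .
\]
The projection $\pi\colon\sY\to Z$ is smooth with generic fiber $(Y_n)_K$. This fiber is integral, also for $n=1$ because $\tau$ is not a square in $K$. Thus $\sY$ is integral of dimension $n$.

Let $\overline\sX$ be the closure of the affine scheme $\sX$ in a projective space over $R$, and let $\overline\sX_0$ be its special fiber, which contains $\sY$ as an open subset. Let $A$ be the local ring of $\sX$ at the generic point of $\sY$. It is an excellent discrete valuation ring with fraction field $L=K_1(X_\varepsilon)$ and residue field $F=\CC(\sY)$.

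\emph{Specialization.} Shrinkability is a birational property. So the generic point of $\overline\sX_{K_1}$ is $R$-equivalent over $L$ to an $L$-point of a proper closed subset $D\subset\overline\sX_{K_1}$. The special fiber $D_0$ of the closure of $D$ has dimension at most $n-1$. Therefore $\sU=\sY\setminus D_0$ is dense in $\sY$, and the generic fiber $U$ of $\sU\to Z$ is a dense open subset of $(Y_n)_K$ with $K(U)=F$.

Let $\delta\in\sY(F)$ be the generic point. Theorem \ref{tR}, applied to $\overline\sX\times_RA$, gives points
\[
\delta=x_0,\ x_1,\ \dots,\ x_l\in\overline\sX_0(F),\qquad x_l\in D_0(F),
\]
and morphisms $\gamma_j\colon\PP^1_F\to(\overline\sX_0)_F$ with $\gamma_j(0)=x_{j-1}$ and $\gamma_j(1)=x_j$.

Now $U_F$ is the fiber of $\sU_F\to Z_F$ over the $F$-point $\pi(\delta)$, so it is closed in $\sU_F$. Suppose that $x_{j-1}\in U_F$, and let $I=\gamma_j^{-1}(\sU_F)$, an open neighborhood of $0$ in $\PP^1_F$. The map $\pi\circ\gamma_j\colon I\to Z_F$ is constant by (1). Hence $\gamma_j$ maps $I$ into $U_F$. The morphism $I\to U_F$ is proper because $I\to\sU_F$ is. Pushing forward the divisor of the function $s/(s-1)$ on $I$, we obtain in $\CH_0(U_F)$ either
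\[
[x_{j-1}]=[x_j]\ \text{ with }x_j\in U_F,\qquad\text{or}\qquad [x_{j-1}]=0,
\]
according as $1\in I$ or not. Since $x_0\in U_F$ and $x_l\notin\sU_F$, it follows that $[\delta]=0$ in $\CH_0(U_F)$. This contradicts Theorem \ref{tChain}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
By Lemma \ref{lRetract} it is enough to check the hypotheses of Proposition \ref{pCriterion}. Choose a chart $\Aff^N\subset\PP^N$ meeting $V$, and let $\Lambda$ consist of the restrictions of polynomials of degree at most $d$.

In case (1), let $h_1,\dots,h_n$ be general polynomials of degree one. By Bertini's theorem they cut out a smooth irreducible curve on the smooth locus of $V\cap\Aff^N$. Its genus is positive by assumption, and $f_n(h)$ has degree at most three.

In case (2), let $h_1$ be general of degree two and let $h_2,\dots,h_n$ be general of degree one. Again we get a smooth irreducible curve. If $g$ is the sectional genus of $V$, then adjunction on a resolution of the surface cut out on $V$ by $h_2,\dots,h_n$ shows that this curve has genus $2g+\deg V-1\ge 1$. The polynomial $f_n(h)=h_1^2+h_1h_2^2+h_2h_3^2+\cdots$ has degree at most four.

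In both cases let $V^\circ$ be a smooth affine open subset of $V\cap\Aff^N$ meeting the curve. Let $t$ be a polynomial of degree one whose zero set meets the curve transversally at a point of $V^\circ$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cCI}]
Order the degrees increasingly, so that $d_c\ge 3$. Let $V$ be a complete intersection of type $(d_1,\dots,d_{c-1})$ whose coefficients are algebraically independent over $\QQ$. It is not linear, and by adjunction its sectional genus is positive unless it is a quadric, in which case $d_c\ge4$. By the preceding proof a very general section of $V$ of degree $d_c$ is not shrinkable. So the geometric generic complete intersection of type $(d_1,\dots,d_c)$ is not shrinkable, and neither is any complete intersection of this type with algebraically independent coefficients. Now apply Lemma \ref{lRetract}.
\end{proof}

\begin{remark}\label{rProducts}
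The hypotheses of Proposition \ref{pCriterion} are preserved when $\Lambda$ is enlarged. By adjunction, a Segre product of at least two projective spaces of positive dimension has positive sectional genus unless it is $\PP^1\times\PP^n$. In every other such product, whatever the dimensions of the factors, the conclusion of Theorem \ref{tMain} therefore holds for a very general hypersurface of degree at least three in each factor.
\end{remark}

\section{Quadratic twists and an induction along a chain of cubic hypersurfaces}\label{sInd}

In this section $K=\CC(\tau)$. For $k\ge 1$ consider the cubic
\[
C_k=\{z_0z_1^2+z_1z_2^2+\dots+z_{k-1}z_k^2=\tau z_0^3\}\subset\PP^k_K .
\]
Its affine part $z_0=1$ is $Y_k$, and we identify $C_{k-1}$ with the hyperplane section $z_k=0$ of $C_k$. The function field of $Y_k$ is $F_k=\CC(z_1,\dots,z_k)$, in which $\tau=f_k(z)$. Let $\delta_k\in Y_k(F_k)$ be the generic point.

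\begin{lemma}\label{lCubics}
\begin{enumerate}
\item For $k\ge 2$ the cubic $C_k$ is smooth, hence geometrically integral.
\item For $k\ge2$ we have $\CH_0(Y_k)=0$.
\item For $k\ge 3$ the point $\delta_{k-2}$ is rationally equivalent on $(C_k)_{F_{k-2}}$ to the $K$-point $p_k=(0:\dots:0:1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The partial derivatives of the equation are
\[
z_1^2-3\tau z_0^2,\qquad 2z_{j-1}z_j+z_{j+1}^2\quad(1\le j<k),\qquad 2z_{k-1}z_k .
\]
Suppose that they all vanish. Multiplying them by $z_0,\dots,z_k$ respectively and starting from the last, we find that all monomials $z_{j-1}z_j^2$ vanish, and then that $z_0=0$. Starting from the first, we now get $z_1=\dots=z_k=0$.

(2) The group $\CH_0(Y_k)$ is a quotient of $\CH_1(\Aff^k_\CC)=0$.

(3) The section $z_{k-1}=0$ of $C_k$ is the cone over $C_{k-2}$ with vertex $p_k$.
\end{proof}

We recall how zero-cycles over a function field act as correspondences. Let $C$ be a smooth projective geometrically integral $K$-variety, let $T$ be a projective $K$-scheme, and let $h\in\Ch(T_{K(C)})$. Extend $h$ to a cycle $\Gamma$ on $C\times T$. For every field $F\supset K$ it induces a homomorphism
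\[
\Ch(C_F)\longrightarrow\Ch(T_F),\qquad x\longmapsto h(x):=\Gamma_*x ,
\]
see \cite[Chapters 8 and 16]{Fu98}. This map does not depend on $\Gamma$, because zero-cycles on $C_F$ can be moved off any proper closed subset. It commutes with extension of $F$ and with push-forward in $T$. The generic point of $C$ acts as the identity. If $h$ comes from $\Ch(T)$, then $h(x)=h$ for every $F$-point $x$. Finally, let $C'\subset C$ be a smooth geometrically integral closed subvariety with generic point $\delta'$. Restricting $\Gamma$ to $C'\times T$ shows that
\begin{equation}\label{fRestrict}
\bigl(h(\delta')\bigr)(x)=h(x)\qquad\text{for all }x\in C'(F).
\end{equation}

For a nonzero homogeneous polynomial $H\in\CC[z_1,\dots,z_k]$ let
\[
D_k(H)=C_k\setminus\{z\in Y_k\mid H(z)\neq0\}.
\]
It is a proper closed subset of $C_k$ which contains the hyperplane section $z_0=0$. The statement that we prove by induction is the following.

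\begin{proposition}\label{pInduction}
Let $k\ge 2$, let $H\in\CC[z_1,\dots,z_k]$ be nonzero and homogeneous, and let $h\in\Ch(D_k(H)_{F_k})$. Then
\[
h(\delta_{k-1})\neq\delta_{k-1}\qquad\text{in }\Ch\bigl((C_k)_{F_{k-1}}\bigr).
\]
\end{proposition}

We need two lemmas. The first says that the generic quadratic twist of a double cover detects the zero-cycles on its branch divisor modulo $2$. It may be compared with the theorem of Bogomolov and Prokhorov \cite{BP13} that the fixed curve of an involution of a rational surface gives a stable invariant.

\begin{lemma}\label{lTwist}
Let $F$ be a field, let $\Omega\subset\Aff^m_F$ be a dense open subset, and let $B\subset\Omega$ be the zero scheme of a nonzero function $P\in\sO(\Omega)$. Let $u$ be an indeterminate and put
\[
T=\{uy^2=P\}\subset(\Omega\times\Aff^1)_{F(u)} ,
\]
so that $B_{F(u)}$ is the subscheme $y=0$ of $T$. If $m\ge 2$, the composition
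\[
\Ch(B)\longrightarrow\Ch(B_{F(u)})\longrightarrow\Ch(T)
\]
is injective. If $m=1$, its kernel is contained in the subgroup generated by $[B]$.
\end{lemma}

\begin{proof}
Consider the $F$-variety
\[
\sT=\{uy_1^2=Py_0^2\}\subset\Omega\times\Aff^1_u\times\PP^1_{(y_0:y_1)} .
\]
Its generic fiber over $\Aff^1_u$ is $T$. So $\CH_0(T)$ is the quotient of $\CH_1(\sT)$ by the classes of curves lying in closed fibers. Put
\[
S=B\times\{0\}\times\PP^1,\qquad E=\Omega\times\{0\}\times\{(0:1)\}.
\]
Both are effective Cartier divisors on $\sT$. Indeed, $E$ is given by $y_0=0$, while $S$ is given by $u=0$ on the chart $y_0=1$ and by $P=0$ on the chart $y_1=1$. We have
\[
\operatorname{div}(u)=S+2E .
\]
Intersection with $S$ \cite[Section 2.6]{Fu98}, followed by push-forward along the proper map $S\to B$, gives a homomorphism
\[
\sigma\colon\CH_1(\sT)\longrightarrow\CH_0(S)\longrightarrow\Ch(B).
\]

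Let $\Gamma$ be an integral curve in a closed fiber. If this is not the fiber $u=0$, then $\Gamma$ misses $S$ and $\sigma[\Gamma]=0$. If $\Gamma\subset S$, then $\sigma[\Gamma]=0$ because $\sO(S)\simeq\sO(-2E)$. There remains the case $\Gamma\subset E\simeq\Omega$. For $m\ge 2$ we have $\CH_1(\Omega)=0$, so again $\sigma[\Gamma]=0$. For $m=1$ we have $\Gamma=E$ and $\sigma[\Gamma]=[B]$.

Thus $\sigma$ induces a map from $\Ch(T)$ to $\Ch(B)$ if $m\geq 2$, and to $\Ch(B)/\langle[B]\rangle$ if $m=1$. A closed point $b\in B$ gives a point of $T$ whose closure is $\{b\}\times\Aff^1_u\times\{(1:0)\}$, and $\sigma$ sends this curve to $[b]$. The lemma follows.
\end{proof}

The second lemma produces such a twist from the single parameter $\tau$. Observe from \eqref{fWeights} that $w_j^{(k)}=2w_j^{(k-1)}$ for $j<k$, whereas $w_k^{(k)}=a_k$ is odd. Let $H\in\CC[z_1,\dots,z_k]$ be homogeneous and not divisible by $z_k$. Then its degree is even, so it can be written as
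\begin{equation}\label{fEven}
H=\widetilde H(z_1,\dots,z_{k-1},z_k^2),
\end{equation}
and $H_0=\widetilde H(z_1,\dots,z_{k-1},0)$ is nonzero and homogeneous.

\begin{lemma}\label{lDescent}
Let $k\ge2$, let $H$ and $H_0$ be as above, and put $F=F_{k-1}$. Suppose that $\xi\in\Ch((Y_{k-1})_F)$ has zero image in $\Ch((Y_k\setminus\{H=0\})_F)$.
\begin{enumerate}
\item If $k\ge3$, then $\xi$ restricts to zero on $(Y_{k-1}\setminus\{z_{k-1}H_0=0\})_F$.
\item If $k=2$, then $\xi$ is a multiple of $[(Y_1)_F]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=k-1$, $v_j=w_j^{(m)}$ and $L=F(u)$. We keep the letters $z_j$ for the generators of $F$, and use $x_j$ and $x_j'$ for coordinates on affine space. Consider the field embedding
\[
\iota\colon F\longrightarrow L,\qquad z_j\longmapsto u^{v_j}z_j .
\]
It sends $\tau=f_m(z)$ to $u^{2^m}\tau$. So the base change of $(Y_k)_F$ along $\iota$ is the hypersurface $f_k(x')=u^{2^m}\tau$ in $\Aff^k_L$. Substitute
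\begin{equation}\label{fSubst}
x'_j=u^{v_j}x_j\quad(1\le j\le m),\qquad x_k'=u^{(a_k+1)/2}\,y .
\end{equation}
Since $v_m+a_k=2^m$ by \eqref{fA}, the equation becomes $f_m(x)+ux_my^2=\tau$. By \eqref{fEven}, $H(x')$ becomes $\widetilde H(x,uy^2)$ times a power of $u$. Put
\[
P=\frac{\tau-f_m(x)}{x_m},\qquad
\Omega=\{x\in\Aff^m_F\mid x_m\ne0,\ \widetilde H(x,P(x))\neq0\}.
\]
The zero scheme of $P$ in $\Omega$ is $B=(Y_m\setminus\{z_mH_0=0\})_F$, so in particular $\Omega$ is not empty. The variety $T=\{uy^2=P\}$ of Lemma \ref{lTwist} is an open subset of the base change of $(Y_k\setminus\{H=0\})_F$ along $\iota$.

The substitution \eqref{fSubst} also identifies the base change of $(Y_m)_F$ along $\iota$ with its base change $(Y_m)_L$ along the inclusion $F\subset L$. We claim that it identifies $\iota^*\xi$ with $\xi_L$. To see this, note that $(Y_m)_F$ is the generic fiber of the first projection of
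\[
\Sigma=\{(z,x)\in\Aff^m_\CC\times\Aff^m_\CC\mid f_m(z)=f_m(x)\},
\]
and extend $\xi$ to a class $\bar\xi\in\CH_m(\Sigma)/2$. The multiplicative group acts on $\Sigma$ with weights $v_j$ on both factors. Let $\alpha,p\colon(\Aff^1_u\setminus\{0\})\times\Sigma\to\Sigma$ be the action and the projection. On Chow groups $p^*$ is surjective, and restriction to $u=1$ is left inverse to both $\alpha^*$ and $p^*$. Hence $\alpha^*\bar\xi=p^*\bar\xi$. Over the generic point of the space with coordinates $(u,z)$ the two sides restrict to $\iota^*\xi$ and $\xi_L$, which proves the claim.

The hypothesis now shows that $\xi|_B$ lies in the kernel of $\Ch(B)\to\Ch(T)$, and we conclude by Lemma \ref{lTwist}. For (2), note that $H_0$ is a monomial in $z_1$, so that $B=(Y_1)_F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pInduction}]
We use induction on $k$. Suppose that $h(\delta_{k-1})=\delta_{k-1}$. Write $H=z_k^aH'$ with $H'$ not divisible by $z_k$. Then $D_k(H)\subset C_{k-1}\cup D_k(H')$, so we can write
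\[
h=r+g,\qquad r\in\Ch\bigl((C_{k-1})_{F_k}\bigr),\quad g\in\Ch\bigl(D_k(H')_{F_k}\bigr).
\]
Put
\begin{equation}\label{fXi}
\xi=\delta_{k-1}-r(\delta_{k-1})\ \in\ \Ch\bigl((C_{k-1})_{F_{k-1}}\bigr).
\end{equation}
The image of $\xi$ on $C_k$ is $g(\delta_{k-1})$, which is supported on $D_k(H')$. So Lemma \ref{lDescent}, for the polynomial $H'$, applies to the restriction of $\xi$ to $Y_{k-1}$.

Let $k=2$. The scheme $C_1$ consists of a $K$-point and of $Y_1=\Spec K(\sqrt\tau)$. As $K$ is algebraically closed in $F_2$, the class $r$ comes from $\Ch(C_1)$. Thus $r(\delta_1)$ restricts to a multiple of $[(Y_1)_{F_1}]$. By Lemma \ref{lDescent}(2) so does $\xi$, and hence $\delta_1$ is such a multiple. This is false: $(Y_1)_{F_1}$ consists of two rational points, and $\delta_1$ is one of them.

Let $k\ge3$. By Lemma \ref{lDescent}(1) and the localization sequence, $\xi$ is the image of a class
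\[
h'\in\Ch(D_{F_{k-1}}),\qquad D=D_{k-1}(z_{k-1}H'_0).
\]
We regard the terms of \eqref{fXi} as correspondences on the smooth cubic $C_{k-1}$ and evaluate them at $\delta_{k-2}$. By \eqref{fRestrict} and Lemma \ref{lCubics}(3),
\[
h'(\delta_{k-2})=\delta_{k-2}-r(\delta_{k-2})=\delta_{k-2}-r(p_k)
\qquad\text{in }\Ch\bigl((C_{k-1})_{F_{k-2}}\bigr).
\]
The class $r(p_k)$ is defined over $K$. By Lemma \ref{lCubics}(2) it comes from $C_{k-1}\setminus Y_{k-1}$, hence from a class $c\in\Ch(D)$. Then $h'+c\in\Ch(D_{F_{k-1}})$ satisfies
\[
(h'+c)(\delta_{k-2})=\delta_{k-2},
\]
contrary to the inductive hypothesis.
\end{proof}

\section{Initial forms and the general case of Theorem \ref{tChain}}\label{sLimit}

Proposition \ref{pInduction} already contains Theorem \ref{tChain} in the case where $K=\CC(\tau)$ and $U$ is defined by a homogeneous polynomial. More precisely, for $n\ge2$ and every nonzero homogeneous $H\in\CC[z_1,\dots,z_n]$ we have
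\begin{equation}\label{fHomog}
[\delta_n]\neq0\qquad\text{in }\Ch\bigl((Y_n\setminus\{H=0\})_{F_n}\bigr).
\end{equation}
Otherwise $\delta_n$ would be the image of a class $h\in\Ch(D_n(H)_{F_n})$. Since $\delta_n$ acts as the identity, this would give $h(\delta_{n-1})=\delta_{n-1}$.

We reduce the general case to \eqref{fHomog} by passing to an initial form.

\begin{proof}[Proof of Theorem \ref{tChain}]
For $n=1$ the scheme $U$ has dimension zero and the assertion is clear. Let $n\ge2$, and suppose that the class of the generic point vanishes. This remains true if we enlarge $K$ or shrink $U$. So we may assume that $K=\CC((\tau))$ and that $U=\{\Phi\neq0\}$ for a nonzero element
\[
\Phi\in Q:=\CC[[\tau]]\otimes_{\CC[\tau]}\CC[z_1,\dots,z_n],
\]
where $\tau$ acts on the second factor as $f_n$. The field $K(U)$ is the fraction field of $Q$.

The graded $\CC[\tau]$-module $\CC[z_1,\dots,z_n]$ is torsion free and lives in non-negative degrees, so it has a homogeneous basis $(b_i)$. Every element of $Q$ is a finite sum $\sum_i c_i(\tau)b_i$ with $c_i\in\CC[[\tau]]$, and the products $f_n^{\,j}b_i$ form a homogeneous $\CC$-basis of $\CC[z_1,\dots,z_n]$. Hence $Q$ embeds in $\CC[[z_1,\dots,z_n]]$. Let $H\neq0$ be the homogeneous part of $\Phi$ of lowest degree, say of degree $e$. It is a polynomial because the weights $w_j=w_j^{(n)}$ are positive.

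Put $F=F_n$. The substitution $z_j\mapsto u^{w_j}z_j$ embeds $\CC[[z_1,\dots,z_n]]$ in $F[[u]]$, and so defines a field embedding
\[
\iota\colon K(U)\longrightarrow F((u)),\qquad \iota(\tau)=u^{2^n}f_n(z).
\]
Take the base change of $U_{K(U)}$ along $\iota$, and write its coordinates as $u^{w_j}x_j$. It becomes the open subset of $\{f_n(x)=f_n(z)\}=(Y_n)_{F((u))}$ on which the function
\[
\Phi_u=u^{-e}\sum_i c_i\bigl(u^{2^n}f_n(z)\bigr)\,u^{\deg b_i}\,b_i(x)
\]
does not vanish, where $\Phi=\sum_ic_i(\tau)b_i$. The generic point of $U$ becomes the point $x=z$.

The function $\Phi_u$ is regular on $(Y_n)_{F[[u]]}$, and since $f_n(z)=f_n(x)$ there, it reduces to $H(x)$ modulo $u$. Thus $\{\Phi_u\ne0\}$ is a smooth $F[[u]]$-scheme with special fiber $(Y_n\setminus\{H=0\})_F$, and $x=z$ is a section of it because $H(z)\neq0$ in $F$. By assumption this section has class zero in $\Ch$ of the generic fiber. Fulton's specialization homomorphism \cite[Section 20.3]{Fu98}, which does not require properness, sends that class to the class of $\delta_n$ on the special fiber. This contradicts \eqref{fHomog}.
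\end{proof}

\end{document}
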